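# First variation and $C^2$ rectifiability of measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if a $d$-varifold in $\mathbb R^n$ has locally bounded first variation, then the part of it with positive density is carried by countably many $C^2$ submanifolds. Neither integer multiplicity nor a lower density bound is assumed. This raises Allard's rectifiability theorem to second order, which is optimal, and it gives a necessary and sufficient condition for a measure to be $C^2$ rectifiable. The same conclusion holds for anisotropic first variations in codimension one. When the density is bounded below, we also prove locality of the mean curvature, linear decay of the $\beta_1$ numbers and, in the stationary case, $C^k$ rectifiability for every $k$. The main tools are an obstacle problem and Kato's inequality.

## 1. Introduction

### 1.1. Background

A Radon measure on $\mathbb R^n$ is *$C^{k,\alpha}$ $d$-rectifiable* if it is carried by countably many $d$-dimensional submanifolds of class $C^{k,\alpha}$. A set is so called if such submanifolds cover $\mathcal H^d$-almost all of it. Anzellotti and Serapioni [AS94] showed that the classes $C^{k-1,1}$ and $C^k$ give the same notion, and that otherwise the notions differ.

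For a Radon measure $\sigma$ and $r_k=10^{-k}$, put
$$\beta_p^\sigma(x,r)^p=\inf_L\frac1{r^d}\int_{B(x,r)}\Big(\frac{\operatorname{dist}(\cdot,L)}r\Big)^p d\sigma,\qquad J^\sigma_{p,\alpha}(x)=\sum_{k\ge0}\frac{\beta_p^\sigma(x,r_k)^2}{r_k^{2\alpha}},$$
where $L$ runs over affine $d$-planes. Building on David and Toro [DT12], Ghinassi [Ghi20] proved that, under mild density assumptions, almost everywhere finiteness of $J^\sigma_{2,\alpha}$ implies $C^{1,\alpha}$ rectifiability. A slightly stronger condition at $\alpha=1$ gives $C^2$ rectifiability. She asked about necessary conditions and about higher orders.

The measures for which one most wants such conclusions come from variational problems. The basic example is the weight of a varifold with locally bounded first variation. Allard [All72] proved that its part with positive density is $C^1$ rectifiable. Menne [Men13] improved this to $C^2$ for *integral* varifolds. Here we obtain $C^2$ rectifiability in the full generality of Allard's theorem.

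The difficulty is the following. Near a typical point most of the mass lies on one sheet. The remaining mass is small, but at no definite rate, and it can pull on that sheet. Already for stationary varifolds, $J_{2,\alpha}$ can be infinite on a set of positive measure for every $\alpha>0$ (Section 5.3).

We therefore use a sign rather than a decay estimate. To see the idea, suppose that $f$ is harmonic and that $u$ solves the obstacle problem $\Delta u=\Lambda\operatorname{sgn}(u-f)$. Kato's inequality gives
$$\Delta|u-f|\ge\Lambda\,\mathbf 1_{\{u\ne f\}}.$$
So if $u-f$ is small in $L^1$ compared with $\Lambda$, then $f$ *equals* the $W^{2,2}$ function $u$ on most of the ball. The argument survives on a varifold, because the term discarded in Kato's inequality has the good sign on every sheet.

### 1.2. Outline of the paper and main results

Throughout, $1\le d<n$ and $U\subset\mathbb R^n$ is open. We use the following notation.

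- Points are written $x=(y,z)\in\mathbb R^d\times\mathbb R^{n-d}$, and $\Pi$ is the orthogonal projection onto $\mathbb R^d\times\{0\}$.
- $B_r$ is the ball of radius $r$ about $0$ in $\mathbb R^d$, and $\mathcal C_r=\{|y|<r,\ |z|<r\}$.
- For a Borel map $f$ from a ball of $\mathbb R^d$ to $\mathbb R^{n-d}$, $\gamma_f$ is the image of Lebesgue measure under $y\mapsto(y,f(y))$.
- $M:N=\sum M_{ij}N_{ij}$, $(DX)_{ij}=\partial_jX_i$, and $\operatorname{sgn}0=0$.
- $\|\zeta\|_{C^{1,1}}$ is the largest of the $L^\infty$ norms of $\zeta$, $\nabla\zeta$ and $D^2\zeta$.

**Definition 1.1.** A *stress* on $U$ is a Radon measure $T$ with values in $n\times n$ matrices whose divergence, the distribution $X\mapsto-\int DX:dT$, is a Radon measure. It is *positive* if $dT/d|T|$ is symmetric and positive semidefinite $|T|$-a.e.

A $d$-varifold $V$ is a Radon measure on $U\times G(n,d)$, where a plane is identified with its orthogonal projection $P$. Its weight $\mu=\|V\|$ is its image on $U$, and its first variation is $\delta V(X)=\int P:DX\,dV$. It has *locally bounded first variation* if $\delta V$ is a Radon measure, whose total variation is then denoted $\|\delta V\|$. It is *stationary* if $\delta V=0$.

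If $V$ has locally bounded first variation, the formula $\int Y:dT_V=\int P:Y(x)\,dV$ defines a positive stress $T_V$ with trace $d\cdot\mu$. The mean curvature $\mathbf H$ is minus the Radon–Nikodym derivative of $\delta V$ with respect to $\mu$. We write $\Theta(x)=\lim_{r\to0}\mu(B(x,r))/|B_r|$.

**Theorem 1.2** (Allard [All72, 5.5]; see also [DDG18]). *If $V$ has locally bounded first variation, then $\Theta$ exists and is finite $\mu$-a.e., and the restriction of $V$ to $\{\Theta>0\}$ is rectifiable. That is, its weight is $\Theta\,\mathcal H^d\llcorner\Sigma$ for a $C^1$ rectifiable set $\Sigma$, and $P$ is almost everywhere the tangent plane of $\Sigma$.*

We begin with two quantitative results on $C^{1,1}$ parametrization. In neither of them is $f$ assumed to be continuous.

**Theorem A.** *Let $T$ be a positive stress on $\mathcal C_2$, let $0<\varepsilon\le1$, and let $f:B_2\to\mathbb R^{n-d}$ be a Borel map with*
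$$|f|\le\varepsilon,\qquad |T-\Pi\gamma_f|(\mathcal C_2)+|\operatorname{div}T|(\mathcal C_2)\le\varepsilon .$$
*Then there is a map $\xi$, whose components have $C^{1,1}$ norm at most $1$, such that*
$$|\{y\in B_1:f(y)\neq\xi(y)\}|\le C(n)\,\varepsilon^{1/3}.$$

The next version allows a nonlinear notion of positivity, and treats one component of $f$ at a time.

**Theorem B.** *Let $K\ge1$, $\rho,\varepsilon\in(0,1]$, $\omega\in[0,1]$ and $e=e_{d+1}$. Let $T$ be a stress on $\mathcal C_2$, $T_0$ a matrix, and $f:B_2\to\mathbb R^{n-d}$ a Borel map. Let $a(x,p)\in\mathbb R^n$ be of class $C^1$ for $x\in\mathcal C_2$ and $|p-e|\le\rho$. Assume that:*

1. *$\langle a(x,p),\frac{dT}{d|T|}(x)\,p\rangle\ge0$ for $|T|$-a.e. $x$ and all such $p$;*
2. *$T_0^{\,t}\,a(0,e)=0$, and $\langle D_pa(0,e)v,T_0v\rangle\ge|v|^2/K$ for $v\in\mathbb R^d\times\{0\}$;*
3. *$|T_0|,|a|,|D_pa|\le K$, $\ |D_xa|\le\varepsilon$, and $|D_pa-D_pa(0,e)|\le\omega$;*
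4. *$|f|\le\varepsilon$ and $|T-T_0\gamma_f|(\mathcal C_2)+|\operatorname{div}T|(\mathcal C_2)\le\varepsilon$.*

*Then there is $\zeta$ with $\|\zeta\|_{C^{1,1}}\le\rho$ such that*
$$|\{y\in B_1:f^1(y)\ne\zeta(y)\}|\le C\omega+C_\rho\,\varepsilon^{1/3}.$$
*Here $C$ depends only on $n$ and $K$, and $C_\rho$ also on $\rho$.*

Our main result on rectifiability is the following.

**Theorem I.**

*(a) If a $d$-varifold $V$ has locally bounded first variation, then $\|V\|\llcorner\{\Theta>0\}$ is $C^2$ $d$-rectifiable.*

*(b) Let $\sigma$ be a Radon measure whose upper $d$-density is positive and finite $\sigma$-a.e. Then $\sigma$ is $C^2$ $d$-rectifiable if and only if $\sigma\ll\|V\|$ for some $d$-varifold $V$ with locally bounded first variation.*

Part (a) is a case of a statement about stresses.

**Theorem II.** *Let $T$ be a positive stress and $S$ a $d$-dimensional $C^1$ submanifold. Let $T_0(x)$ be the density of $T$ with respect to $\mathcal H^d\llcorner S$. Then $\{x\in S:\operatorname{rank}T_0(x)\ge d\}$ is $C^2$ $d$-rectifiable.*

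Next let $d=n-1$. An *elliptic integrand* is a $C^2$ function $F:U\times(\mathbb R^n\setminus\{0\})\to(0,\infty)$ that is even and positively $1$-homogeneous in the second variable $p$, with $D_p^2F(x,p)$ positive definite on $p^\perp$. Describe a hyperplane by a unit normal $\nu$. The first variation of $\int F(x,\nu)\,dV$ is
$$\delta_FV(X)=\int\langle D_xF,X\rangle+B(x,\nu):DX\ dV,\qquad B(x,\nu)=F(x,\nu)I-\nu\otimes D_pF(x,\nu).$$

**Theorem III.** *Let $F$ be an elliptic integrand and $V$ an $(n-1)$-varifold for which $\delta_FV$ is a Radon measure. Then the restriction of $\|V\|$ to the set of points of positive lower density is $C^2$ $(n-1)$-rectifiable.*

A lower bound on the density gives more.

**Theorem IV.** *Let $V$ have locally bounded first variation and $\Theta\ge1$ $\mu$-a.e. Let $S$ be a $d$-dimensional $C^2$ submanifold with mean curvature vector $H_S$. Then for $\mu$-a.e. $x\in S$,*
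$$\int_{B(x,r)}\operatorname{dist}(\cdot,S)\,d\mu=o(r^{d+2})\qquad\text{and}\qquad\mathbf H(x)^\perp=H_S(x).$$
*Consequently, at $\mu$-a.e. $x\in U$, $\beta_1^\mu(x,r)=O(r)$ and $J^\mu_{1,\alpha}(x)<\infty$ for all $\alpha<1$.*

**Theorem V.** *If $V$ is stationary and $\Theta\ge1$ $\mu$-a.e., then $\mu$ is $C^k$ $d$-rectifiable for every $k$.*

**Remark 1.3.** The class $C^2$ in Theorem I cannot be improved, even for stationary varifolds. Theorems IV and V fail without the density bound, and Theorem II fails without positivity. See Section 5.

### 1.3. Plan of the paper

In Section 2 we deduce Theorems I(a), II and III from Theorem B. In Section 3 we prove Theorems A and B. Section 4 contains the proofs of Theorems IV and V. In Section 5 we prove Theorem I(b) and give examples.

### 1.4. Motivation and related work

Schätzle [Sch04] obtained second order rectifiability for integral varifolds of codimension one with sufficiently integrable mean curvature. He also proved a locality theorem for integral varifolds [Sch09]. Menne [Men13] proved $C^2$ rectifiability and the identity $\mathbf H=H_S$ for all integral varifolds with locally bounded first variation. His proof goes through multivalued approximation and decay estimates. Theorems I and IV, with Brakke's theorem that $\mathbf H$ is normal for integral varifolds [Bra78, 5.8], give a short new proof of that result.

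For real multiplicities, Santilli [San21] proved $C^2$ rectifiability assuming both a lower density bound and bounded mean curvature. Kolasiński and Santilli [KS25] treated the anisotropic case in codimension one, assuming bounded anisotropic mean curvature and $\mathcal H^{n-1}\llcorner\operatorname{spt}\mu\ll\mu$. These works touch the support by balls. In our setting the support may be all of $\mathbb R^n$. To our knowledge, Theorem III is new even for integral varifolds.

For integral varifolds, Theorem V is due to Brena, De Lellis and Franceschini [BDF25]. A recent preprint [OAI26] bounds the dimension of the singular set of a stationary integral varifold by $d-1$. Both concern integer multiplicities.

First order rectifiability for anisotropic varifolds was proved in [DDG18], and for measures satisfying a linear PDE in [ADHR19]. In the plane, a divergence-free positive stress is locally the cofactor matrix of the Hessian of a convex function. In that case Theorem II follows from Alberti's theorem on singular sets of convex functions [Alb94]. Characterizations of higher order rectifiability by pointwise approximation are given in [San19] and [DNI19].

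The ingredients of our proofs are classical. They are Kato's inequality [Kat72], the truncation of Sobolev functions [Liu77], and level set estimates in the style of Boccardo and Gallouët [BG89]. Testing an anisotropic first variation in the direction $D_pF$ goes back to Allard [All86]. The new step is to compare the varifold with the solution of an obstacle problem built from its main sheet.

### 1.5. Further developments

We do not know an analogue of Theorem III in higher codimension, where we have no substitute for hypothesis (1) of Theorem B. Our proofs of Theorems IV and V use Allard's isoperimetric inequality, and we do not treat their anisotropic versions. The exponent $1/3$ in Theorem A is probably not optimal.

## 2. Proof of Theorems I(a), II and III on $C^2$ rectifiability

In this section we assume Theorem B.

### 2.1. A sufficient condition involving stresses

Let $T$ be a stress, $S$ a $d$-dimensional $C^1$ submanifold, and $T_0$ the density of $T$ with respect to $\mathcal H^d\llcorner S$. Given $x\in S$, choose orthonormal coordinates in which $x=0$ and the tangent plane of $S$ at $x$ is $\mathbb R^d\times\{0\}$. Let $T^r$ be $r^{-d}$ times the image of $T$ under division by $r$. Let $f_r$ be the map whose graph is $S/r$ near the origin.

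**Lemma 2.1.** *For $\mathcal H^d$-a.e. $x\in S$, as $r\to0$,*
$$\sup_{B_4}|f_r|+|T^r-T_0(x)\gamma_{f_r}|(\mathcal C_4)+|\operatorname{div}T^r|(\mathcal C_4)\longrightarrow0. \tag{2.1}$$
*Moreover $T_0(x)e=0$ for every vector $e$ normal to $S$ at $x$.*

*Proof.* Apply the Lebesgue–Besicovitch differentiation theorem with respect to $\mathcal H^d\llcorner S$. For almost every $x$,
$$|T-T_0(x)\mathcal H^d\llcorner S|(B(x,r))=o(r^d),\qquad|\operatorname{div}T|(B(x,r))=O(r^d).$$
Also $f_r\to0$ in $C^1$, and $|\operatorname{div}T^r|(\mathcal C_4)=r^{1-d}|\operatorname{div}T|(\mathcal C_{4r})$. This gives (2.1).

In the limit, the measure $T_0(x)\mathcal H^d\llcorner(\mathbb R^d\times\{0\})$ is divergence free in $\mathcal C_4$. Test it with $\langle\cdot,e\rangle\chi v$, where $\chi$ is a cutoff and $v\in\mathbb R^n$. We get $\langle v,T_0(x)e\rangle=0$. ∎

**Proposition 2.2.** *Let $a\in C^1(U\times(\mathbb R^n\setminus\{0\});\mathbb R^n)$ satisfy*
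$$\Big\langle a(x,p),\frac{dT}{d|T|}(x)\,p\Big\rangle\ge0\quad\text{for $|T|$-a.e. $x$ and all $p\ne0$.} \tag{2.2}$$
*Let $\Sigma\subset S$ be a Borel set. Suppose that at a.e. $x\in\Sigma$, for all unit normals $e$ and all nonzero tangent vectors $v$,*
$$T_0(x)^t\,a(x,e)=0,\qquad\langle D_pa(x,e)v,T_0(x)v\rangle>0. \tag{2.3}$$
*Then $\Sigma$ is $C^2$ $d$-rectifiable.*

*Proof.* We may assume $\mathcal H^d(S)<\infty$. Remove from $\Sigma$ a $C^2$ rectifiable Borel subset of maximal measure. The remainder $\Sigma'$ meets every $C^2$ submanifold of dimension $d$ in a null set. By the Lusin–Whitney theorem [Fed69, 3.1.15], it also meets every $C^{1,1}$ graph in a null set.

Suppose $\mathcal H^d(\Sigma')>0$. Choose a density point $x$ of $\Sigma'$ in $S$ at which (2.1) and (2.3) hold, and use the coordinates above. We apply Theorem B to $T^r$, $f_r$, $T_0(x)$ and $(x',p)\mapsto a(rx',p)$, once for each of the normals $e_{d+1},\dots,e_n$.

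The constant $K$ can be taken independent of $r$ and of $\rho\le1/2$. First choose $\omega$ so that $(n-d)C\omega\le|B_1|/4$. By continuity of $D_pa$, choose $\rho$ so that the last inequality in (3) holds for all small $r$. By (2.1), we may take $\varepsilon\to0$ as $r\to0$.

Thus for all small $r$, the map $f_r$ agrees with a $C^{1,1}$ map on at least half of $B_1$. Since $x$ is a density point of $\Sigma'$, some $C^{1,1}$ graph meets $\Sigma'$ in positive measure. This is a contradiction. ∎

### 2.2. Positive stresses and varifolds

*Proof of Theorem II.* Take $a(x,p)=p$. Then (2.2) holds. At almost every point, $T_0(x)$ is symmetric and positive semidefinite, and by Lemma 2.1 it vanishes on the normal space. If its rank is at least $d$, it is positive definite on the tangent plane. So (2.3) holds, and Proposition 2.2 applies. ∎

*Proof of Theorem I(a).* Cover almost all of the set $\Sigma$ of Theorem 1.2 by countably many $C^1$ submanifolds $S_i$. At a.e. $x\in\Sigma\cap S_i$, the density of $T_V$ with respect to $\mathcal H^d\llcorner S_i$ is $\Theta(x)$ times the projection onto the tangent plane. It has rank $d$, so Theorem II applies. ∎

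### 2.3. Anisotropic integrands

*Proof of Theorem III.* Each $F(x,\cdot)$ is a norm with strictly convex unit ball. By [DDG18, Theorems 1.2 and 1.3], the restriction of $V$ to the set of positive lower density is therefore rectifiable. Write its weight as $\theta\,\mathcal H^{n-1}\llcorner\Sigma$ with $\theta>0$.

Define $T$ by $\int Y:dT=\int B(x,\nu):Y(x)\,dV$. Since $\delta_FV$ is a Radon measure and $D_xF$ is locally bounded, $T$ is a stress. Take $a=D_pF$, and suppress $x$ from the notation. Euler's identity gives
$$\langle a(p),B(\nu)p\rangle=F(\nu)F(p)-\langle D_pF(p),\nu\rangle\langle D_pF(\nu),p\rangle .$$
Since $F$ is a norm, $|\langle D_pF(p),\nu\rangle|\le F(\nu)$ and $|\langle D_pF(\nu),p\rangle|\le F(p)$. So the expression is nonnegative, and (2.2) follows by integration in $\nu$.

Let $S$ be a $C^1$ hypersurface. At a.e. $x\in\Sigma\cap S$ we have $T_0=\theta B(e)$, where $e$ is either unit normal. From $\langle D_pF(e),e\rangle=F(e)$ we get $B(e)^tD_pF(e)=0$. From $D_p^2F(e)e=0$ we get, for nonzero $v\perp e$,
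$$\langle D_p^2F(e)v,B(e)v\rangle=F(e)\langle D_p^2F(e)v,v\rangle>0 .$$
So (2.3) holds. Apply Proposition 2.2 to countably many hypersurfaces $S$ that cover almost all of $\Sigma$. ∎

## 3. The results on parametrization

### 3.1. The comparison function

We recall the truncation theorem for second derivatives.

**Theorem 3.1** ([Liu77]; see also [FJM02, Proposition A.2]). *For $u\in W^{2,2}(B_2)$ and $\rho>0$ there is $\zeta\in C^{1,1}(\mathbb R^d)$ with*
$$\|\zeta\|_{C^{1,1}}\le\rho,\qquad|\{y\in B_2:\zeta\ne u\}|\le C(d)\,\rho^{-2}\|u\|^2_{W^{2,2}(B_2)} .$$

**Lemma 3.2.** *Let $A$ be a symmetric $d\times d$ matrix with $K^{-1}I\le A\le KI$, and let $\rho,\varepsilon\in(0,1]$. Suppose $\|\phi\|_{L^1(B_2)}\le K\varepsilon$, and put $\Lambda=\varepsilon^{1/3}$. Then there is $\zeta$ with $\|\zeta\|_{C^{1,1}}\le\rho$ such that*
$$\|\zeta\|_{W^{1,1}(B_2)}\le C_\rho\Lambda^2,\qquad\|D^2\zeta\|_{L^1(B_2)}\le C\Lambda+C_\rho\Lambda^2, \tag{3.1}$$
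$$\int_{B_2}\big|\operatorname{sgn}(\zeta-\phi)\,A:D^2\zeta-\Lambda\mathbf 1_{\{\zeta\ne\phi\}}\big|\,dy\le C_\rho\Lambda^2. \tag{3.2}$$
*Here $C$ depends only on $d$ and $K$, and $C_\rho$ also on $\rho$.*

*Proof.* Let $u\in W_0^{1,2}(B_2)$ minimize the convex functional
$$\int_{B_2}\tfrac12\langle A\nabla u,\nabla u\rangle+\Lambda|u-\phi|\ dy .$$
Comparison with $0$ gives $\|\nabla u\|_{L^2}^2\le C\Lambda\varepsilon=C\Lambda^4$. Hence $\|u\|_{W^{1,1}}\le C\Lambda^2$.

For $\varphi\in C_c^\infty(B_2)$, take the one-sided derivatives of the functional in the directions $\pm\varphi$. They give
$$\Big|\int\langle A\nabla u,\nabla\varphi\rangle+\Lambda\operatorname{sgn}(u-\phi)\varphi\ dy\Big|\le\Lambda\int_{\{u=\phi\}}|\varphi|\,dy .$$
So $A:D^2u$ is a function bounded by $\Lambda$, and it equals $\Lambda\operatorname{sgn}(u-\phi)$ a.e. on $\{u\neq\phi\}$. Therefore $\|u\|_{W^{2,2}(B_2)}\le C\Lambda$, and
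$$\operatorname{sgn}(u-\phi)\,A:D^2u=\Lambda\mathbf 1_{\{u\ne\phi\}}\quad\text{a.e.}$$

Take $\zeta$ from Theorem 3.1. The set $Z=\{\zeta\ne u\}$ has measure at most $C\rho^{-2}\Lambda^2$. Almost everywhere outside $Z$, the first and second derivatives of $\zeta$ and $u$ agree. On $Z$, all the integrands in (3.1) and (3.2) are bounded by $C$. The estimates follow. ∎

### 3.2. Proofs of Theorems A and B

*Proof of Theorem B.* Let $A$ be the symmetric matrix of the quadratic form $v\mapsto\langle D_pa(0,e)v,T_0v\rangle$ on $\mathbb R^d$. Apply Lemma 3.2, with a larger $K$, to $A$ and $\phi=f^1$. Let $\zeta$ be the resulting function and $\zeta_s$ its mollification at scale $s$.

Fix $\chi\in C_c^\infty(\mathcal C_2)$ with $0\le\chi\le1$ and $\chi=1$ on $\overline{\mathcal C_1}$. Let $\vartheta:\mathbb R\to[-1,1]$ be smooth, odd and nondecreasing. Put
$$g(y,z)=z^1-\zeta_s(y),\qquad X=\chi\,\vartheta(g)\,a(x,\nabla g).$$
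Since $|\nabla g-e|\le\rho$, the field $X$ is well defined and of class $C^1$. Its derivative is
$$DX=\chi\,\vartheta'(g)\,a\otimes\nabla g+Y,\qquad Y=\vartheta(g)\big(\chi\,D_pa\,D^2g+\chi\,D_xa+a\otimes\nabla\chi\big).$$
Both $|X|$ and $|Y|$ are bounded by a constant $C$ that does not depend on $\vartheta$ or $s$.

By (1), the first term of $DX$ has nonnegative integral against $T$. This is the only use of positivity. By (4),
$$\int Y:dT\le\int DX:dT\le C\varepsilon .$$
Using (4) again, we may replace $T$ by $T_0\gamma_f$:
$$\int_{B_2}T_0:Y(y,f(y))\,dy\le C\varepsilon. \tag{3.3}$$

We now estimate the three terms of $Y$. By (2), (3) and the definition of $A$,
$$\begin{aligned}
|T_0:(D_pa\,D^2g)+A:D^2\zeta_s|&\le C\omega|D^2\zeta_s|,\\
|T_0:D_xa|&\le C\varepsilon,\\
|T_0:(a\otimes\nabla\chi)|=|\langle T_0^{\,t}a(x,\nabla g),\nabla\chi\rangle|&\le C(\varepsilon+|\nabla\zeta_s|).
\end{aligned}$$
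Insert these into (3.3), and use that $\vartheta$ is odd. Let $s\to0$, and then let $\vartheta\to\operatorname{sgn}$ pointwise. Dominated convergence gives
$$\int_{B_2}\chi(y,f(y))\operatorname{sgn}(\zeta-f^1)\,A:D^2\zeta\,dy\le C\big(\varepsilon+\omega\|D^2\zeta\|_{L^1(B_2)}+\|\nabla\zeta\|_{L^1(B_2)}\big).$$
Since $\chi(y,f(y))=1$ for $y\in B_1$, estimates (3.1) and (3.2) yield
$$\Lambda\,|\{y\in B_1:\zeta\ne f^1\}|\le C\omega\Lambda+C_\rho\Lambda^2 .$$
Divide by $\Lambda=\varepsilon^{1/3}$. ∎

*Proof of Theorem A.* Apply Theorem B to each component of $f$, with $a(x,p)=p$, $T_0=\Pi$, $\rho=1$ and $\omega=0$. ∎

## 4. Varifolds with a lower density bound

### 4.1. Two estimates

Let $V$ be a varifold on $\mathcal C_4$ with locally bounded first variation. Let $g\in C^2(\mathcal C_4)$, $\psi\in C^2(\mathbb R)$ and $\chi\in C_c^\infty(\mathcal C_4)$. Testing with $X=\chi\psi'(g)\nabla g-\psi(g)\nabla\chi$ gives the identity
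$$\int\chi\,\psi''(g)|P\nabla g|^2+\chi\,\psi'(g)\,P:D^2g\ dV=\int\psi(g)\,P:D^2\chi\ dV+\delta V(X). \tag{4.1}$$

Suppose that $|g|\le5$, $|\nabla g|\le2$ and $\chi\ge0$. Given $h>0$, choose $\psi$ even and convex, with $\psi(0)=0$, $|\psi'|\le2$ and $\psi''\ge1/h$ on $[-h,h]$. Then (4.1) gives
$$\frac1h\int_{\{|g|<h\}}\chi|P\nabla g|^2dV\le C_\chi\Big(\int|g|\,d\mu+\|\delta V\|(\{g\ne0\})\Big)+2\int_{\{g\ne0\}}\chi\,|P:D^2g|\,dV. \tag{4.2}$$

Allard's isoperimetric inequality [All72, 7.1] has the following consequence. If $\Theta\ge1$ $\mu$-a.e. and $w\in C^1_c$ satisfies $0\le w\le1$, then
$$\mu(\{w=1\})\le C\,\mu(\{w>0\})^{1/d}\Big(\int|P\nabla w|\,dV+\int w\,d\|\delta V\|\Big). \tag{4.3}$$

For a map $g=(g^i)$ with values in $\mathbb R^{n-d}$, put $|D^Vg|^2=\sum_i|P\nabla g^i|^2$.

**Lemma 4.1.** *Suppose $\Theta\ge1$ $\mu$-a.e. Let $g:\mathcal C_4\to\mathbb R^{n-d}$ be of class $C^2$ with $|g|\le5$. Assume that*
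$$\int|g|\,d\mu+\|\delta V\|(\{g\neq0\})\le N,\qquad\int_{\mathcal C_3\cap\{|g|<h\}}|D^Vg|^2\,dV\le Nh\quad\text{for all }h>0 .$$
*Then for every Borel set $E\subset\mathcal C_2$,*
$$\int_E|g|\,d\mu\le CN\,\mu(E)^{1/(d+1)}.$$

*Proof.* Let $0<h\le5$. Let $w$ be the product of two cutoffs. The first is supported in $\mathcal C_3$ and equals $1$ on $\mathcal C_2$. The second is a fixed smooth function of $|g|/h$, which vanishes for $|g|\le h/2$ and equals $1$ for $|g|\ge h$.

Chebyshev's inequality gives $\mu(\{|g|>h/2\})\le2N/h$. By Cauchy–Schwarz,
$$\int|P\nabla w|\,dV\le\frac Ch\,(Nh)^{1/2}\Big(\frac Nh\Big)^{1/2}+C\frac Nh\le C\frac Nh .$$
Also $\int w\,d\|\delta V\|\le N\le5N/h$. So (4.3) gives
$$\mu(\mathcal C_2\cap\{|g|>h\})\le C(N/h)^{1+1/d}.$$
The lemma follows by integrating $\min\{\mu(E),\,C(N/h)^{1+1/d}\}$ in $h$. ∎

### 4.2. Proof of Theorem IV

Let $\lambda$ be the restriction of $\mu+\|\delta V\|$ to $U\setminus S$. By Theorem 1.2 and differentiation of measures, $\mu$-a.e. $x\in S$ has the following properties:

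- $0<\Theta(x)<\infty$ and $\lambda(B(x,r))=o(r^d)$;
- $x$ is a $\mu$-Lebesgue point of $\mathbf H$ and of $P$, and $P(x)$ is the tangent plane of $S$;
- the part of $\|\delta V\|$ that is singular with respect to $\mu$ has density zero at $x$.

Fix such a point. Take coordinates in which $x=0$ and $S$ is locally the graph of $\xi\in C^2$ with $D\xi(0)=0$. Put $g=z-\xi(y)$ and
$$\mathcal E(r)=r^{-d-2}\int_{\mathcal C_r}|g|\,d\mu .$$

Rescale $V$ by the factor $1/r$, and replace $g$ by $g(r\,\cdot)/r$. The Hessian of the new function is $O(r)$. In $\mathcal C_4$, the set where it does not vanish has mass $o(1)$ and first variation $o(r)$. By (4.2), applied to each component, the hypotheses of Lemma 4.1 hold with
$$N=Cr\big(\mathcal E(4r)+o(1)\big).$$
Apply that lemma to the part of $\mathcal C_2$ where the function does not vanish. We obtain
$$\mathcal E(2r)\le o(1)\big(\mathcal E(4r)+1\big).$$
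It follows that $\mathcal E(r)\to0$. Since $\operatorname{dist}(\cdot,S)\le|g|$ near $x$, this proves the first assertion.

Now apply (4.1) in the original scale to $g^i$, with $\psi(t)=t$. Take $\chi=\chi_0(\cdot/r)$ for a fixed cutoff $\chi_0\ge0$ with $\chi_0(0)>0$. The term $\int g^iP:D^2\chi\,dV$ is $o(r^d)$ because $\mathcal E(r)\to0$. The term $\delta V(g^i\nabla\chi)$ is $o(r^d)$ because $g^i\nabla\chi$ is bounded and vanishes on $S$. Hence
$$\delta V(\chi\nabla g^i)=\int\chi\,P:D^2g^i\,dV+o(r^d).$$
Divide by $\int\chi\,d\mu$ and let $r\to0$. This gives
$$-\langle\mathbf H(x),\nabla g^i(x)\rangle=P(x):D^2g^i(x)=-\langle H_S(x),\nabla g^i(x)\rangle ,$$
where the last equality holds because $g^i$ vanishes on $S$. The vectors $\nabla g^i(x)$ span the normal space, so $\mathbf H(x)^\perp=H_S(x)$.

Finally, by Theorem I, countably many such $S$ carry $\mu$. Within $B(x,r)$, $S$ lies at distance $O(r^2)$ from its tangent plane at $x$. So $\beta_1^\mu(x,r)=O(r)$ at $\mu$-a.e. point. ∎

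### 4.3. Proof of Theorem V

We call a smooth map *minimal* if its graph is a minimal submanifold.

**Lemma 4.2.** *There is $C_0=C_0(n)$ such that for all $\theta\ge1$ and $\tau>0$ there is $\varepsilon>0$ with the following property. Let $V$ be stationary in $\mathcal C_4$, with $\Theta\ge1$ $\mu$-a.e. Suppose that for some Borel map $f$ on $B_4$,*
$$|f|\le\varepsilon,\qquad|T_V-\theta\,\Pi\gamma_f|(\mathcal C_4)\le\varepsilon .$$
*Let $0<\eta\le\varepsilon$, and let $\xi$ be minimal on $B_4$ with*
$$|D\xi|\le\varepsilon,\qquad|D^2\xi|\log(1/\eta)\le\varepsilon,\qquad\int_{\mathcal C_4}|z-\xi(y)|\,d\mu\le\eta .$$
*Then there is a minimal map $\xi'$ on $B_1$ with*
$$\|\xi'-\xi\|_{C^2(B_1)}\le C_0\eta,\qquad\int_{\mathcal C_1}|z-\xi'(y)|\,d\mu\le\tau\eta .$$

*Proof.* Consider a sequence of such data with $\varepsilon\to0$, and omit the index. It suffices to construct $\xi'$ along a subsequence, with the last integral equal to $o(\eta)$. The hypotheses imply that $\xi\to0$ uniformly. By interior estimates, $\xi\to0$ smoothly on compact subsets of $B_4$. Put $g=z-\xi(y)$ and $\delta=\sup|D^2\xi|$.

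*Step 1: gradient bounds.* Let $P_\xi$ be the tangent plane of the graph of $\xi$ above $y$. Minimality gives $P_\xi:D^2g^i=0$. The vectors $\nabla g^i$ span the normal space of $P_\xi$, so $|P-P_\xi|\le C|D^Vg|$. Thus
$$|P:D^2g^i|\le C\delta\,|D^Vg|.$$
Fix a cutoff $\chi_*\ge0$ equal to $1$ on $\mathcal C_3$, and set
$$L=\sup_{h>0}\frac1h\int_{\{|g|<h\}}\chi_*|D^Vg|^2\,dV .$$
By (4.2), $L\le C\eta+C\delta\int\chi_*|D^Vg|\,dV$. In particular $L$ is finite.

Split the last integral over $\{|g|<\eta\}$ and the $O(\log(1/\eta))$ sets $\{h\le|g|<2h\}$, where $h=2^j\eta$. Since $\mu(\{|g|\ge h\})\le\eta/h$, Cauchy–Schwarz bounds each piece by $C(L\eta)^{1/2}$. As $\delta\log(1/\eta)\to0$, we conclude that
$$L\le C\eta,\qquad\int_{\mathcal C_3}|P:D^2g^i|\,dV=o(\eta). \tag{4.4}$$
By Lemma 4.1, the functions $|g|/\eta$ are uniformly integrable on $\mathcal C_2$ with respect to the measures $\mu$.

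*Step 2: a harmonic limit.* Let $\Omega$ be the set of $y\in B_2$ at which $\frac{d\mu}{d\gamma_f}(y,f(y))\ge\frac12$. Let $\gamma$ be the part of $\gamma_f$ that lies above $\Omega$. Then $|B_2\setminus\Omega|\to0$ and $\gamma\le2\mu$.

On $\mathcal C_2$, the measure $|T_V-\theta\Pi\gamma|$ has mass $o(1)$ and is at most $C\mu$. Uniform integrability therefore gives
$$\int_{\mathcal C_2}\Big(1+\frac{|g|}\eta\Big)\,d|T_V-\theta\,\Pi\gamma|\longrightarrow0. \tag{4.5}$$
Taking traces, the same holds with $\mu-\theta\gamma$ in place of $T_V-\theta\Pi\gamma$.

The maps $\phi=\mathbf 1_\Omega\,(f-\xi)/\eta$ are uniformly integrable on $B_2$ and have $L^1$ norm at most $2$. Along a subsequence they converge weakly in $L^1(B_2)$ to a map $w$.

Use (4.1) with $\psi(t)=t$ and $\chi=\chi_1(y)\chi_2(z)\in C_c^\infty(\mathcal C_2)$, where $\chi_2=1$ near $0$. By (4.4) and (4.5), $\int\phi\,\Delta\chi_1\to0$. So $w$ is harmonic, and $\|w\|_{L^1(B_2)}\le2$.

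*Step 3: strong convergence.* Fix $i$ and $\kappa\in(0,1)$. Apply Lemma 3.2 to $\kappa\phi^i$, with $A=I$, $\rho=1$ and $\Lambda=\kappa^{1/3}$. Let $\zeta$ be the resulting function and $\zeta_s$ its mollification.

Use (4.1) for the function $\kappa g^i/\eta-\zeta_s(y)$. Take $\psi$ even and convex with $\psi(0)=0$ and $|\psi'|\le1$. Take $\chi\in C_c^\infty(\mathcal C_2)$ with $0\le\chi\le1$ and $\chi=1$ on $\mathcal C_{3/2}$. Discard the term containing $\psi''$, which is nonnegative. By (4.4) and (4.5),
$$\int_{B_2}\chi(y,f(y))\,\psi'(\zeta_s-\kappa\phi^i)\,\Delta\zeta_s\,dy\le C\kappa+C\|\zeta_s\|_{L^1(B_2)}+o(1),$$
where the $o(1)$ is uniform in $s$ and $\psi$. Let $s\to0$ and $\psi'\to\operatorname{sgn}$. By (3.1) and (3.2),
$$|\{y\in B_{3/2}:\phi^i\neq\zeta/\kappa\}|\le C\kappa^{1/3}+o(1).$$
For fixed $\kappa$, the functions $\zeta/\kappa$ are bounded in $C^{1,1}$. Since $\kappa$ is arbitrary, the sequence $\phi$ is precompact for convergence in measure on $B_{3/2}$. With uniform integrability, this gives $\phi\to w$ in $L^1(B_{3/2})$.

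*Step 4: the new graph.* By the implicit function theorem in $C^{2,1/2}(\overline{B_{3/2}})$, the minimal surface system has a unique small solution for small Dirichlet data. The solution depends smoothly on the data, and its derivative at zero is harmonic extension.

Let $\xi'$ be the solution with boundary values $\xi+\eta w$. Then $\xi'=\xi+\eta w+o(\eta)$ in $C^2$. Interior estimates for $w$ give the first conclusion, with $C_0$ depending only on $n$. By (4.5) and Step 3,
$$\frac1\eta\int_{\mathcal C_1}|z-\xi'(y)|\,d\mu=\theta\int_{B_1\cap\Omega}|\phi-w|\,dy+o(1)=o(1).\qquad∎$$

*Proof of Theorem V.* Fix an integer $N\ge2$. Let $S$ be one of countably many $C^1$ graphs that carry $\mu$. Let $x\in S$ be a point at which (2.1) holds for $T_V$ with $T_0(x)=\theta\,\Pi$ and $\theta\ge1$. This is true of $\mu$-a.e. $x\in S$. We use the coordinates of Section 2.1.

Take $\varepsilon$ from Lemma 4.2 with $\tau=4^{-d-1-N}$. Choose $\eta_0$ small, and then $R_0$ small. Put $R_j=4^{-j}R_0$ and $\eta_j=4^{-Nj}\eta_0$. Starting from $\xi_0=0$, we construct minimal maps $\xi_j$ on $B_{4R_j}$ such that
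$$\int_{\mathcal C_{4R_j}}|z-\xi_j(y)|\,d\mu\le\eta_jR_j^{d+1},\qquad\sup_{B_{R_j}}|D^l(\xi_{j+1}-\xi_j)|\le C_0\,\eta_jR_j^{1-l}\quad(l=0,1,2). \tag{4.6}$$

The first inequality holds for $j=0$ by (2.1). Suppose $\xi_0,\dots,\xi_j$ have been constructed. Summing the second inequality gives
$$|D\xi_j|\le C\eta_0,\qquad R_j|D^2\xi_j|\le C4^{-j}\eta_0 .$$
If $\eta_0$ is small, then $C\eta_0\le\varepsilon$ and $C4^{-j}\eta_0\log(1/\eta_j)\le\varepsilon$ for all $j$. So Lemma 4.2 applies at scale $R_j$ and produces $\xi_{j+1}$.

The difference $\xi_{j+1}-\xi_j$ solves a linear elliptic system with smooth coefficients. By interior estimates, the second bound in (4.6) holds for every $l$ on $B_{R_j/2}$, with a constant depending on $l$. Since $\eta_j$ is a constant multiple of $R_j^N$, the Taylor polynomials of $\xi_j$ of degree $N-1$ at $0$ converge to a polynomial $q$, and $|\xi_j-q|\le CR_j^N$ on $B_{R_j}$. Therefore
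$$\int_{\mathcal C_r}|z-q(y)|\,d\mu=O(r^{d+N}).$$

Near $x$, the graph of $q$ is also a smooth graph over the fixed plane over which $S$ is a graph. By the last estimate and (2.1), the function that defines $S$ is approximately differentiable of order $N-1$ at the point below $x$.

A function that is approximately differentiable of order $N-1$ almost everywhere on a set agrees with $C^{N-1}$ functions outside subsets of arbitrarily small measure [LT94]. So $\mu\llcorner S$ is $C^{N-1}$ rectifiable. As $N$ is arbitrary, the theorem follows. ∎

## 5. Remarks and complements

### 5.1. Necessary conditions

*Proof of Theorem I(b).* Suppose $\sigma\ll\|V\|$. At $\sigma$-a.e. point, the derivative $d\sigma/d\|V\|$ is finite and the upper density of $\sigma$ is positive. Hence $\Theta>0$ $\sigma$-a.e., and Theorem I(a) shows that $\sigma$ is $C^2$ rectifiable.

Conversely, suppose that $\sigma$ is $C^2$ rectifiable. Choose $C^2$ submanifolds $S_i$ and cutoffs $\chi_i\ge0$ such that each $S_i\cap\operatorname{spt}\chi_i$ is compact and the sets $S_i\cap\{\chi_i>0\}$ together carry $\sigma$. Let $V_i$ be the varifold of $S_i$ with multiplicity $\chi_i$. It has finite mass and finite first variation. So does $V=\sum c_iV_i$, if $c_i>0$ decrease fast enough. Finiteness of the upper density gives $\sigma\ll\mathcal H^d$. Hence $\sigma\ll\|V\|$. ∎

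### 5.2. Sharpness of the result

Every $C^2$ arc is part of a stationary $1$-varifold. Let $c:[0,\ell]\to\mathbb R^2$ parametrize the arc by length. Its first variation is
$$\langle c',X(c)\rangle\big|_0^\ell-\int_0^\ell\langle c'',X(c)\rangle\,ds .$$
A ray from a point $q$ in a unit direction $v$ has first variation $-\langle v,X(q)\rangle$. Prolong the arc by the tangent rays at its two ends. At each point $c(s)$ with $c''(s)\neq0$, attach the ray in the direction $-c''(s)$, and integrate these rays with weight $|c''(s)|\,ds$. The resulting varifold is stationary and has positive density along the arc.

For each $\alpha>0$ there is a $C^2$ arc that is not $C^{2,\alpha}$ rectifiable [AS94, Proposition 3.3]. So Theorem I is sharp. In this example $\mathbf H=0$, while the arc has nonzero curvature on a set of positive measure. Thus Theorems IV and V need the density bound.

### 5.3. The $\beta$ numbers need not decay

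Take the plane $\{z=0\}\subset\mathbb R^{d+1}$ with multiplicity $1$. For each $k\ge1$, add the plane $\{z=r_k/2\}$ with multiplicity $k^{-2}$. This varifold is stationary and rectifiable.

At every point $x$ of the first plane, $\beta_2^\mu(x,r_k)^2\ge ck^{-2}$. Hence $J^\mu_{2,\alpha}(x)=\infty$ for every $\alpha>0$. So Theorem I cannot be obtained by applying the criterion of [Ghi20] to $\|V\|$, even for a small $\alpha$.

### 5.4. Positivity is needed away from the surface

Let $\Gamma\subset\mathbb R^2$ be the graph of a $C^{1,1/2}$ function $\xi$, chosen so that $\Gamma$ is not $C^2$ rectifiable [AS94]. Let $G$ be the Whitney extension of the first order jet of $z-\xi(y)$ from $\Gamma$. Then $G$ is $C^1$, it is smooth off $\Gamma$, and locally $|D^2G|\le C\operatorname{dist}(\cdot,\Gamma)^{-1/2}$.

Put $u=G$ above $\Gamma$ and $u=0$ below it. Then $D^2u$ is a Radon measure, and its cofactor matrix $T$ is a symmetric, divergence-free stress. The density of $T$ on $\Gamma$ is a positive multiple of the tangent projection. So Theorem II becomes false if positivity is assumed only on $S$.
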